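\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cH}{H}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
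\newcommand{\mc}{\mathcal}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Murphy's law and Cohen-Macaulay approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every singularity of finite type over $\ZZ$ occurs, up to smooth factors, on the Hilbert scheme of smooth arithmetically Cohen-Macaulay curves in $\PP^4$, and on that of smooth arithmetically Gorenstein curves in $\PP^5$. Both codimensions are the least possible. For smooth curves in $\PP^3$ we prove the same up to nilpotents, and obtain smooth space curves in every positive characteristic which do not lift to characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this article is the local structure of the Hilbert scheme at Cohen-Macaulay and Gorenstein subvarieties of small codimension.

Let $k$ be an algebraically closed field. A subscheme of $\PP^N_k$ of positive dimension is called ACM, respectively AG, if its homogeneous coordinate ring is Cohen-Macaulay, respectively Gorenstein. By work of G.\ Ellingsrud \cite{ell} the Hilbert scheme is smooth at ACM subschemes of codimension two. The same is true at AG subschemes of codimension three; see J.\ O.\ Kleppe and R.\ M.\ Mir\'o-Roig \cite{km}. Both facts come from structure theorems for the free resolution. In the next codimension there are examples of obstructed deformations and non-reduced components, e.g.\ \cite{kle:06}, and M.\ Reid \cite{rei} has given a general structure theory for Gorenstein codimension four. It has remained open which singularities actually occur there.

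R.\ Vakil \cite{vak} proved that many moduli spaces satisfy \emph{Murphy's law}: they exhibit all singularities of finite type over $\ZZ$, up to smooth factors. His list contains smooth surfaces in $\PP^5$ and singular surfaces in $\PP^4$. It also contains smooth curves and Cohen-Macaulay singularities, but in these two cases there is no bound on the embedding dimension, and he asks whether the law holds for curves in $\PP^3$. For related results on finite schemes see D.\ Erman \cite{erm} and J.\ Jelisiejew \cite{jel}.

We show that Murphy's law sets in as soon as the structure theorems stop.

\begin{thmA}[cf.\ \ref{thm.acm}]
Murphy's law holds for smooth ACM curves in $\PP^4$. More generally, it holds for normal ACM varieties of any fixed dimension $m\geq1$ and any fixed codimension $c\geq3$, and for smooth ones if $m\leq3$.
\end{thmA}

\begin{thmB}[cf.\ \ref{thm.ag}]
Murphy's law holds for smooth AG curves in $\PP^5$. More generally, it holds for smooth AG curves, and for smooth AG surfaces, of any fixed codimension $c\geq4$.
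\end{thmB}

In particular no structure theorem in these codimensions can imply that equations lift to characteristic zero.

\begin{corA}[cf.\ \ref{cor.lift}]
Suppose $k$ has characteristic $p>0$ and let $n\geq1$. There are a smooth ACM curve in $\PP^4_k$ and a smooth AG curve in $\PP^5_k$ which have embedded liftings to $W_n(k)$ but not to $W_{n+1}(k)$.
\end{corA}

Without the ACM condition the method reaches codimension two.

\begin{thmC}[cf.\ \ref{cor.two} and \ref{thm.space}]
Murphy's law holds for smooth surfaces in $\PP^4$ and for smooth threefolds in $\PP^5$. It holds up to nilpotents for smooth connected curves in $\PP^3$.
\end{thmC}

Thus Vakil's question on space curves has a positive answer for the reduced Hilbert scheme. We do not prove the scheme-theoretic statement in $\PP^3$. The reduced one suffices for the embedded lifting problem (cf.\ \cite[Sec.\ 22]{har} for background), where to our knowledge no counterexample in $\PP^3$ was known.

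\begin{corB}[cf.\ \ref{cor.space}]
If $k$ has positive characteristic, there is a smooth connected curve in $\PP^3_k$ with no embedded lifting to characteristic zero.
\end{corB}

The main idea is taken from R.\ Ile \cite{ile}. He shows that the Cohen-Macaulay approximation of M.\ Auslander and R.-O.\ Buchweitz \cite{ab} induces maps between deformation functors of pairs (algebra, module), and that these maps are formally smooth when suitable Ext groups vanish \cite[Theorems A and B]{ile}. Over a Gorenstein ring no condition is needed if the depth of the module is one less than the dimension; see \cite[5.14]{ile}, which extends a result of A.\ Ishii \cite{ish}.

We take for the algebra a complete intersection of large degree containing a given curve $C$. A single maximal Cohen-Macaulay module then approximates two different modules: a syzygy of a line bundle on $C$, and the ideal of an ACM variety $Y$. It follows that the Hilbert scheme has the same singularity at $Y$ as at $C$; see Theorem \ref{thm.transfer}. It is essential that the complete intersection deforms together with the module.

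Several other ingredients are familiar. The correspondence between maximal Cohen-Macaulay modules and ideals of height two is in J.\ Herzog and M.\ K\"uhl \cite{hk}, and is a standard tool in Gorenstein liaison \cite{ch,som}. The comparison of a variety with a divisor of large degree on it follows B.\ Fantechi and R.\ Pardini \cite{fp}, as does Vakil's treatment of curves. Kleppe \cite{kle:89,kle:06} has compared the deformations of linked schemes, and those of an ACM scheme and its Gorenstein divisors. Universality itself enters through the two theorems quoted in Section \ref{sec.univ}.

Section \ref{sec.prel} fixes the terminology. In Section \ref{sec.maps} we prove the projective versions of the smoothness criteria, and in Section \ref{sec.approx} we apply them to curves. Theorems A and B are deduced in Section \ref{sec.div}. Section \ref{sec.two} treats codimension two and ends with the proof of Theorem C.

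\section{Preliminaries}\label{sec.prel}
\subsection{Smooth equivalence}
Put $\Lambda=k$ in characteristic zero and $\Lambda=W(k)$ otherwise. Deformation functors are defined on local Artin $\Lambda$-algebras with residue field $k$. Throughout, $R'\ra R$ denotes a surjection of such rings with kernel $J\cong k$.

Two complete local noetherian $\Lambda$-algebras with residue field $k$ are \emph{smoothly equivalent} if they become isomorphic after adjoining finitely many power series variables to each. All functors below classify deformations of finitely many projective schemes, coherent sheaves and maps, and have hulls by Schlessinger's criterion \cite{sch}. We write $F\sim G$ if the hulls of $F$ and $G$ are smoothly equivalent. This is the case if there is a smooth map $F\ra G$, since one hull is then a power series ring over the other.

For a closed subscheme $Y$ of $\PP^N_k$ let $\Hilb_Y$ be the functor of embedded deformations. It is prorepresented by the complete local ring $R^Y$ of the Hilbert scheme of $\PP^N_\Lambda$ at $Y$.

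\begin{defn}
A \emph{singularity} is a ring $\Sigma=\hat{\OO}_{Z_\Lambda,z}$ where $Z$ is a scheme of finite type over $\ZZ$ and $z\in Z(k)$. \emph{Murphy's law} holds for a class of subschemes if every singularity $\Sigma$ is smoothly equivalent to $R^Y$ for some $Y$ in the class. It holds \emph{up to nilpotents} if for every $\Sigma$ there is a $Y$ in the class such that $\Sigma_{\mathrm{red}}$ and $R^Y_{\mathrm{red}}$ are smoothly equivalent.
\end{defn}

\subsection{Universality}\label{sec.univ}
The next two results are stated in the sources in terms of smooth morphisms of pointed schemes. They give the versions below because a non-empty smooth $k$-scheme has a $k$-point and the conditions involved are open.

\begin{thm}[Mn\"ev's theorem for schemes; {\cite{laf,lv}}]\label{thm.mnev}
Given a singularity $\Sigma$, there are finitely many distinct points $p_i$ and distinct lines $\ell_j$ in $\PP^2_k$ with the following property. The functor of those deformations of the points and lines which preserve all the incidences $p_i\in\ell_j$ has a hull smoothly equivalent to $\Sigma$.
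\end{thm}

\begin{thm}[{\cite[Theorems 1.1 (M2a) and 4.4]{vak}}]\label{thm.vakil}
Given a singularity $\Sigma$, there is a smooth connected projective surface $S$ over $k$, with $\omega_S$ very ample and $\cH^1(\OO_S)=0$, such that the hull of $\Def_S$ is smoothly equivalent to $\Sigma$.
\end{thm}

\subsection{Complete intersections}\label{sec.ci}
Let $X\subset\PP^N_k$ be a smooth complete intersection of dimension $n\geq3$, defined by forms $f_1,\dots,f_s$ of degrees $d_1,\dots,d_s$. We allow $s=0$. Then $\omega_X=\OO_X(e)$ where $e=\sum d_i-N-1$. Put $\cH^p_*(E)=\bigoplus_j\cH^p(E(j))$ and $\Gamma_*=\cH^0_*$. We have $\cH^p_*(\OO_X)=0$ for $0<p<n$. A sheaf is \emph{split} if it is a finite direct sum of sheaves $\OO_X(j)$.

\begin{lem}\label{lem.bourbaki}
Let $P$ be locally free of rank $r\geq2$ on $X$ with $\det P\cong\OO_X(a)$. For $m\gg0$ a general map $\OO_X(-m)^{r-1}\ra P$ gives an exact sequence
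\begin{equation}\label{eq.bourbaki}
0\ra\OO_X(-m)^{r-1}\lra P\lra\II_{Y/X}(h)\ra0,\qquad h=a+(r-1)m.
\end{equation}
Here $Y$ is non-empty, Cohen-Macaulay of pure codimension $2$ in $X$, and smooth outside a closed subset of codimension at least $4$ in $Y$.
\end{lem}
\begin{proof}
Apart from non-emptiness this is S.\ Kleiman's Bertini theorem \cite{kl}, which holds in every characteristic. If $Y$ is empty the sequence splits and $\OO_X(-m)$ is a summand of $P$. This happens for only finitely many $m$.
\end{proof}

\section{Maps of deformation functors induced by exact sequences}\label{sec.maps}
Let $X$ be as in Section \ref{sec.ci}. By a deformation $X_R$ of $X$ we mean a lifting of the forms $f_i$ to $R$, together with the $R$-flat subscheme of $\PP^N_R$ which they define. For a coherent sheaf $E$ on $X$, the functor $\Def_{(X,E)}$ classifies pairs of an $X_R$ and an $R$-flat coherent sheaf on $X_R$ lifting $E$. It is not changed by twisting $E$.

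The following criterion is modelled on \cite[Theorems A and B, 5.14]{ile}.

\begin{prop}\label{prop.smooth}
Let $\xi\colon0\ra E'\ra E\ra E''\ra0$ be an exact sequence of coherent sheaves on $X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $E$ is split and $\Ext^1(E,E'')=0=\Ext^1(E',E)$, then $\Def_{(X,E')}\sim\Def_{(X,E'')}$.
\item If $E'$ is split and $\Ext^1(E',E)=0=\Ext^2(E'',E')$, then $\Def_{(X,E)}\sim\Def_{(X,E'')}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mc{F}$ and $\mc{G}$ be $R'$-flat coherent sheaves on $X_{R'}$ with closed fibres $F$ and $G$. Apply $\Hom(\mc{F},-)$ to $0\ra G\otimes J\ra\mc{G}\ra\mc{G}_R\ra0$. By flatness and adjunction we get exact sequences
\begin{equation}\label{eq.lift}
\Ext^i_{X_{R'}}(\mc{F},\mc{G})\lra\Ext^i_{X_R}(\mc{F}_R,\mc{G}_R)\lra\Ext^{i+1}_X(F,G)\otimes J.
\end{equation}
Since $\cH^1_*(\OO_X)=0$, it follows that every deformation of a split sheaf is split. In particular it lifts from $X_R$ to any $X_{R'}$.

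Let $\Def_{(X,\xi)}$ classify deformations of $X$ together with exact sequences of flat sheaves lifting $\xi$. We show that it maps smoothly to the two functors in question. So let a deformation $\xi_R$ be given, and a lifting to $R'$ of $X_R$ and of one of the two non-split terms. Lift the split term as well.

(i) Suppose the quotient has been lifted. By \eqref{eq.lift} with $i=0$ and $\Ext^1(E,E'')=0$, the map onto it lifts. The lifted map is surjective, and its kernel is flat and completes a lifting of $\xi_R$. Suppose instead that the subsheaf has been lifted. Its inclusion lifts since $\Ext^1(E',E)=0$. A map of flat sheaves which is injective on the closed fibre is injective with flat cokernel, so again $\xi_R$ lifts.

(ii) If the middle term has been lifted, we lift the inclusion as in (i). If the quotient has been lifted, the extension class lifts by \eqref{eq.lift} with $i=1$ and $\Ext^2(E'',E')=0$. An extension of flat sheaves is flat.
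\end{proof}

The next two lemmas relate these functors to the Hilbert scheme.

\begin{lem}\label{lem.ideal}
Let $Y\subset X$ be a closed subscheme of codimension at least $2$ such that $\cH^1(\II_{Y/\PP^N}(d_i))=0$ for all $i$. Then $\Def_{(X,\II_{Y/X})}\sim\Hilb_Y$.
\end{lem}
\begin{proof}
Let $D_Y$ be the functor of pairs $Y_R\subset X_R$ with $Y_R$ flat. Given such a pair and a lifting $Y_{R'}\subset\PP^N_{R'}$ of $Y_R$, the vanishing hypothesis shows that the equations of $X_R$ lift to forms vanishing on $Y_{R'}$. Hence $D_Y\ra\Hilb_Y$ is smooth.

We claim that $D_Y\ra\Def_{(X,\II_{Y/X})}$ is bijective. A deformation $\mc{J}$ of $\II_{Y/X}$ has a finite locally free resolution since $X$ is smooth. Its determinant is a deformation of $\OO_X$, hence trivial. Outside $Y$ the sheaf $\mc{J}$ is invertible and equal to its determinant. As $X_R$ is Cohen-Macaulay and $Y$ has codimension at least $2$, the trivialisation extends to a map $\mc{J}\ra\OO_{X_R}$, and this map generates $\Hom(\mc{J},\OO_{X_R})\cong R$. On the closed fibre it is a non-zero multiple of the inclusion. So it is injective with flat cokernel, and $\mc{J}$ is isomorphic to the ideal of a unique $Y_R$.
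\end{proof}

\begin{lem}\label{lem.line}
Let $C\subset X$ be a smooth curve such that $\cH^1(\II_{C/\PP^N}(d_i))=0$ for all $i$, and let $L$ be a line bundle on $C$, regarded as a sheaf on $X$. Then $\Def_{(X,L)}\sim\Hilb_C$.
\end{lem}
\begin{proof}
A deformation of $L$ is locally cyclic by Nakayama's lemma. Hence it is a line bundle on the subscheme $C_R\subset X_R$ defined by its annihilator, and $C_R$ is flat with closed fibre $C$. The resulting map $\Def_{(X,L)}\ra D_C$ is smooth because $\cH^2(\OO_C)=0$. The map $D_C\ra\Hilb_C$ is smooth by the previous proof.
\end{proof}

\section{Cohen-Macaulay approximation of curves}\label{sec.approx}
We first replace a curve by a vector bundle without intermediate cohomology.

\begin{prop}\label{prop.bundle}
Let $X$ be as in Section \textup{\ref{sec.ci}} with $e\geq-1$. Let $C\subset X$ be a smooth connected curve such that $\cH^1(\II_{C/\PP^N}(d_i))=0$ for all $i$. Then there is a locally free sheaf $P$ on $X$ of rank at least $2$ such that
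\begin{enumerate}[label=\textup{(\roman*)}]
\item $\det P\cong\OO_X(a)$ for some $a$, and $\cH^p_*(P)=0$ for $0<p<n$;
\item $\Def_{(X,P)}\sim\Hilb_C$.
\end{enumerate}
\end{prop}
\begin{proof}
A general line bundle of degree $g(C)-1$ has no cohomology. So there is a line bundle $L$ on $C$ with
\begin{equation}\label{eq.L}
\cH^0(L(j))=0\ \text{ for } j\leq-1,\qquad\cH^1(L(j))=0\ \text{ for } j\geq-1.
\end{equation}
By Lemma \ref{lem.line}, $\Def_{(X,L)}\sim\Hilb_C$.

Sheafify a minimal free resolution of $\Gamma_*(L)$ over $\Gamma_*(\OO_X)$. With $K_0=L$ we get sequences
\begin{equation}\label{eq.syz}
0\ra K_{i+1}\lra E_i\lra K_i\ra0
\end{equation}
which stay exact under $\Gamma_*$. By \eqref{eq.L} each $E_i$ is a sum of sheaves $\OO_X(-j)$ with $j\geq0$. We have $\cH^1_*(K_{i+1})=0$, and $\cH^p_*(K_{i+1})\cong\cH^{p-1}_*(K_i)$ for $2\leq p<n$. Therefore, for $0\leq i\leq n-2$ and $0<p<n$,
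\begin{equation}\label{eq.coh}
\cH^p_*(K_i)\cong\begin{cases}\cH^1_*(L)&\text{if }p=i+1,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $0\leq i\leq n-3$. The group $\Ext^1(E_i,K_i)$ is a sum of groups $\cH^1(K_i(j))$ with $j\geq0$. By Serre duality, $\Ext^1(K_{i+1},E_i)$ is dual to a sum of groups $\cH^{n-1}(K_{i+1}(j+e))$ with $j\geq0$. Since $e\geq-1$, all these groups vanish by \eqref{eq.coh} and \eqref{eq.L}. Put $K=K_{n-2}$. Proposition \ref{prop.smooth} (i), applied to the sequences \eqref{eq.syz}, gives $\Def_{(X,K)}\sim\Def_{(X,L)}$.

Next we form the Cohen-Macaulay approximation of $K$. By \eqref{eq.coh} and duality on $X$ and on $C$,
\[
\bigoplus_j\Ext^1(K,\OO_X(j))\cong\Gamma_*(\omega_C\otimes L^{-1})(-e).
\]
This is a non-zero finitely generated graded module. A set of homogeneous generators defines an extension
\begin{equation}\label{eq.approx}
0\ra G\lra P\lra K\ra0
\end{equation}
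with $G$ split and $\Ext^1(P,\OO_X(j))=0$ for all $j$. By duality $\cH^{n-1}_*(P)=0$. For $0<p<n-1$ the module $\cH^p_*(P)$ vanishes because $\cH^p_*(G)$ and $\cH^p_*(K)$ do. Since $P$ is torsion-free, $\Gamma_*(P)$ is finitely generated, and it is maximal Cohen-Macaulay. As $X$ is smooth, $P$ is locally free. Both $G$ and $K$ have positive rank. The determinant of $L$ on $X$ is trivial since $C$ has codimension at least $2$, so \eqref{eq.syz} and \eqref{eq.approx} give (i).

Finally, $\Ext^1(G,P)=0$ by (i). The group $\Ext^2(K,G)$ is dual to $\cH^{n-2}(K\otimes G^\vee(e))$, which is zero by \eqref{eq.coh}. Proposition \ref{prop.smooth} (ii) gives $\Def_{(X,P)}\sim\Def_{(X,K)}$, and (ii) follows.
\end{proof}

\begin{thm}\label{thm.transfer}
Let $C\subset\PP^N_k$ be a smooth connected curve and let $3\leq c\leq N-1$. Then there is a normal ACM variety $Y\subset\PP^N_k$ of codimension $c$ such that $\Hilb_Y\sim\Hilb_C$. If $\dim Y\leq3$ then $Y$ can be taken smooth.
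\end{thm}
\begin{proof}
In a smooth projective variety of dimension at least $3$, a general hypersurface section of large degree containing a given smooth curve is smooth \cite{ak}. Hence $C$ lies on a smooth complete intersection $X$ of $s=c-2\geq1$ forms of arbitrarily large degrees, and $n=N-c+2\geq3$. Take the degrees so large that Proposition \ref{prop.bundle} applies. Let $P$ be the resulting bundle and let $Y$ be given by Lemma \ref{lem.bourbaki}.

From \eqref{eq.bourbaki} we get
\begin{equation}\label{eq.acm}
\cH^p_*(\II_{Y/X})=0\qquad\text{for }1\leq p\leq n-2=\dim Y.
\end{equation}
Since $X$ is ACM, the same holds for $\II_{Y/\PP^N}$, so $Y$ is ACM. In particular $Y$ is connected. It is normal by Serre's criterion, and smooth if $\dim Y\leq3$.

We apply Proposition \ref{prop.smooth} (ii) to \eqref{eq.bourbaki}. The group $\Ext^1(\OO_X(-m),P)$ vanishes since $\cH^1_*(P)=0$. The group $\Ext^2(\II_{Y/X}(h),\OO_X(-m))$ is dual to $\cH^{n-2}(\II_{Y/X}(h+m+e))$, which vanishes by \eqref{eq.acm}. Together with Lemma \ref{lem.ideal} this gives
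\[
\Hilb_Y\sim\Def_{(X,\II_{Y/X})}\sim\Def_{(X,P)}\sim\Hilb_C.\qedhere
\]
\end{proof}

\begin{rem}
For $c=2$ one would have $X=\PP^N$ and $e=-N-1$. Then the vanishing of $\Ext^1(K_{n-2},E_{n-3})$ is no longer available. This is as it must be, by Ellingsrud's theorem.
\end{rem}

\section{Deforming divisors of large degree}\label{sec.div}
Let $S$ be a smooth connected projective variety and $\nu\colon S\ra\PP^N_k$ an unramified morphism. The normal sheaf $\mc{N}_\nu=\nu^*T_{\PP^N}/T_S$ is locally free, and $\OO_S(1)=\nu^*\OO(1)$ is ample. Let $\Def_\nu$ classify deformations of $S$ together with liftings of $\nu$. If $\nu$ is a closed immersion then $\Def_\nu=\Hilb_S$. The next lemma adapts the argument of \cite{fp} to unramified maps.

\begin{lem}\label{lem.divisor}
Suppose $\dim S\geq2$ and $\cH^1(\OO_S)=0$. Let $\epsilon\in\{0,1\}$ and $d\gg0$. If $Z\in|\omega_S^{-\epsilon}(d)|$ is a smooth divisor on which $\nu$ restricts to a closed immersion, then $\Hilb_{\nu(Z)}\sim\Def_\nu$.
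\end{lem}
\begin{proof}
By Serre vanishing and duality we may assume that $\cH^1(\OO_S(Z))=0$ and $\cH^1(\mc{N}_\nu(-Z))=0$. Let $D$ classify triples $(S_R,\nu_R,Z_R)$ where $Z_R\subset S_R$ is a flat divisor lifting $Z$.

As $\cH^1(\OO_S)=0$, the line bundle $\OO(Z_R)$ is isomorphic to $\omega_{S_R/R}^{-\epsilon}(d)$. It therefore extends over every lifting of $(S_R,\nu_R)$. So does the section defining $Z_R$, since $\cH^1(\OO_S(Z))=0$. Hence $D\ra\Def_\nu$ is smooth.

Now let a triple over $R$ and a lifting $Z'\subset\PP^N_{R'}$ of $\nu_R(Z_R)$ be given. Identify the underlying space of $Z'$ with $Z$. For an affine open $U\subset S$ consider liftings
\[
Z'|_U\xrightarrow{\ \iota\ }U'\xrightarrow{\ \nu'\ }\PP^N_{R'}
\]
of the given data such that $\nu'\iota$ is the inclusion. They exist: $U'$, $\iota$ and $\nu'$ can be chosen separately by smoothness, and $\nu'\iota$ then differs from the inclusion by a section of $\nu^*T_{\PP^N}$ over $Z\cap U$, which we extend to $U$ and subtract from $\nu'$.

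The scheme $U'$ is unique up to isomorphism, with automorphism group $T_S(U)$. Since $T_S$ is a subbundle of $\nu^*T_{\PP^N}$, the map $\iota$ is determined by $\nu'$. The admissible changes of $\nu'$ are the sections of $\nu^*T_{\PP^N}$ whose image in $\mc{N}_\nu$ vanishes on $Z$. Thus the liftings have no non-trivial automorphisms, and their isomorphism classes form a torsor under $\mc{N}_\nu(-Z)$. As $\cH^1(\mc{N}_\nu(-Z))=0$ there is a global lifting. So $D\ra\Hilb_{\nu(Z)}$ is smooth.
\end{proof}

\begin{prop}\label{prop.curves}
For each $N\geq4$, Murphy's law holds for smooth connected curves in $\PP^N$.
\end{prop}
\begin{proof}
Let $S$ be a surface as in Theorem \ref{thm.vakil}. Choose $m>0$ with $\cH^1(\omega_S^m)=0$ and $h^0(\omega_S^m)>N$. Then $N+1$ general sections of $\omega_S^m$ define a morphism $\nu\colon S\ra\PP^N$. Failure to embed a given subscheme of length $2$ is a condition of codimension $N\geq4$ on the sections. Tangent directions form a family of dimension $3$, and pairs of points one of dimension $4$. So $\nu$ is unramified, and injective outside a finite set.

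Since $\cH^1(\OO_S)=0$, every deformation $\nu_R$ is given by sections of $\omega_{S_R/R}^m$. These lift because $\cH^1(\omega_S^m)=0$. Hence $\Def_\nu\ra\Def_S$ is smooth. For $d\gg0$ a general $Z\in|\OO_S(d)|$ is a smooth connected curve which avoids the finite set. Apply Lemma \ref{lem.divisor} with $\epsilon=0$.
\end{proof}

\begin{thm}\label{thm.acm}
Let $m\geq1$ and $c\geq3$. Murphy's law holds for normal ACM varieties of dimension $m$ in $\PP^{m+c}$, and for smooth ones if $m\leq3$.
\end{thm}
\begin{proof}
Combine Proposition \ref{prop.curves} and Theorem \ref{thm.transfer} with $N=m+c$.
\end{proof}

\begin{thm}\label{thm.ag}
Let $m\in\{1,2\}$ and $c\geq4$. Murphy's law holds for smooth AG varieties of dimension $m$ in $\PP^{m+c}$.
\end{thm}
\begin{proof}
By Theorem \ref{thm.acm} a given singularity is smoothly equivalent to $R^Y$ for a smooth ACM variety $Y\subset\PP^{m+c}$ of dimension $m+1\geq2$. In particular $\cH^1(\OO_Y)=0$. For $d\gg0$ a general $Z\in|\omega_Y^{-1}(d)|$ is smooth and connected, and $\Hilb_Z\sim\Hilb_Y$ by Lemma \ref{lem.divisor} with $\epsilon=1$. The ideal of $Z$ in the coordinate ring of $Y$ is isomorphic to $\Gamma_*(\omega_Y)(-d)$, a shift of the canonical module. Hence $Z$ is AG by \cite[3.3.18]{bh}.
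\end{proof}

\begin{cor}\label{cor.lift}
Suppose $k$ has characteristic $p>0$ and let $n\geq1$. There are a smooth ACM curve in $\PP^4_k$ and a smooth AG curve in $\PP^5_k$ which have embedded liftings to $W_n(k)$ but not to $W_{n+1}(k)$.
\end{cor}
\begin{proof}
Take $\Sigma=W_n(k)$, which comes from $\Spec\ZZ/p^n$. A ring smoothly equivalent to $\Sigma$ maps to $W_n(k)$ and is killed by $p^n$.
\end{proof}

\section{Deforming subvarieties of codimension two}\label{sec.two}
We now take $X=\PP^n$. If one does not insist on the ACM property, large twists supply all the vanishing needed in Proposition \ref{prop.smooth}. For space curves the next result is close to Kleppe's results on liaison \cite{kle:89}.

\begin{prop}\label{prop.two}
Let $3\leq n\leq5$ and let $Z\subset\PP^n_k$ be a closed subscheme of codimension at least $2$. Then there is a smooth connected $Y\subset\PP^n_k$ of codimension $2$ such that $\Hilb_Y\sim\Hilb_Z$.
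\end{prop}
\begin{proof}
For a coherent sheaf $K$ and $m\gg0$ choose an exact sequence
\[
0\ra K'\lra\OO(-m)^r\lra K\ra0
\]
with $K'$ of rank at least $2$. We have $\Ext^1(\OO(-m),K)=0$. The group $\Ext^1(K',\OO(-m))$ is dual to $\cH^{n-1}(K'(m-n-1))$. This is a quotient of $\cH^{n-2}(K(m-n-1))$, which vanishes because $n\geq3$. So $\Def_{(\PP^n,K')}\sim\Def_{(\PP^n,K)}$ by Proposition \ref{prop.smooth} (i). Start with $K=\II_Z$ and repeat the step until the kernel is a locally free sheaf $P$. By Lemma \ref{lem.ideal}, $\Def_{(\PP^n,P)}\sim\Hilb_Z$.

Now apply Lemma \ref{lem.bourbaki} to $P$ with a new $m\gg0$. The resulting $Y$ is smooth. It is connected because $\cH^1(\II_Y)\cong\cH^1(P(-h))=0$. We have $\Ext^1(\OO(-m),P)=0$, and $\Ext^2(\II_Y(h),\OO(-m))$ is dual to
\[
\cH^{n-2}(\II_Y(h+m-n-1))\cong\cH^{n-2}(P(m-n-1))=0.
\]
Proposition \ref{prop.smooth} (ii) and Lemma \ref{lem.ideal} finish the proof.
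\end{proof}

\begin{cor}\label{cor.two}
Murphy's law holds for smooth surfaces in $\PP^4$ and for smooth threefolds in $\PP^5$.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop.two} to the curves of Proposition \ref{prop.curves}.
\end{proof}

For $\PP^3$ we need another source of singularities. A \emph{configuration} is a collection of distinct lines $A_i$ and $B_j$ in $\PP^3_k$ such that the $A_i$ are pairwise disjoint and the $B_j$ are pairwise disjoint. Their union $C_0$ is a nodal curve. Let $\Conf$ be the functor of those deformations of the lines in which $A_i$ and $B_j$ continue to meet whenever they meet over $k$. To meet means that the $4\times4$ determinant formed from bases of the two lines vanishes. Two such lines intersect in a section and form a plane conic. Hence the union of the deformed lines is a flat deformation of $C_0$.

\begin{lem}\label{lem.conf}
Every singularity is smoothly equivalent to the hull of $\Conf$ for some configuration.
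\end{lem}
\begin{proof}
Take points and lines as in Theorem \ref{thm.mnev}. In general affine coordinates, $p_i=(s_i,t_i)$ with the $s_i$ distinct and the $t_i$ distinct, and $\ell_j$ is given by $t=\alpha_js+\beta_j$ with $\alpha_j\neq0$. We describe lines in $\PP^3$ as two-dimensional subspaces of $k^2\oplus k^2$. Put
\begin{gather*}
B'=k^2\oplus0,\qquad B''=0\oplus k^2,\qquad A_0=k(1,0)\oplus k(1,0),\\
A_i=k(s_i,1)\oplus k(t_i,1),\qquad B_j=\text{the graph of }\ \lambda_j\begin{pmatrix}\alpha_j&\beta_j\\0&1\end{pmatrix}.
\end{gather*}
The lines $A_0,A_i$ are pairwise disjoint. For general $\lambda_j\in k^*$ so are the lines $B',B'',B_j$. The lines $A_0,A_i$ all meet $B'$ and $B''$, and $A_0$ meets every $B_j$. The determinant for $A_i$ and $B_j$ is $\pm\lambda_j(\alpha_js_i+\beta_j-t_i)$.

Consider deformations of this configuration together with a basis of $R^4$, lifting the standard one, in which $B'$, $B''$ and $A_0$ keep the form above. Such bases exist and lift along $R'\ra R$, so this functor is smooth over $\Conf$. In such a basis the other lines also keep the form above, with $s_i,t_i,\alpha_j,\beta_j,\lambda_j$ in $R$. The remaining conditions are $t_i=\alpha_js_i+\beta_j$ for $p_i\in\ell_j$. So the functor is the product of the functor in Theorem \ref{thm.mnev} and a smooth one, which accounts for the basis and the $\lambda_j$.
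\end{proof}

In the Hilbert scheme the nodes of $C_0$ need not persist. To keep them we double the lines $B_j$, using the construction of D.\ Ferrand \cite{fer}.

\begin{prop}\label{prop.double}
For every configuration there are a curve $C\subset\PP^3_k$, a prorepresentable functor $T\sim\Conf$ with ring $R^T$, and a surjection $R^C\ra R^T$ with nilpotent kernel.
\end{prop}
\begin{proof}
Let $a$ and $b$ be the numbers of lines $A_i$ and $B_j$. Since $C_0$ is a local complete intersection, $\II_{C_0}|_{B_j}$ is locally free of rank $2$. Choose $q>0$ so large that the bundles $(\II_{C_0}|_{B_j})^\vee(q)$ are globally generated and
\begin{equation}\label{eq.q}
q+1>a+2b-\chi(\OO_{C_0}).
\end{equation}
General sections of these bundles vanish nowhere, and so give a surjection
\[
\phi\colon\II_{C_0}\lra\mc{M}=\bigoplus_j\OO_{B_j}(q).
\]
Define $C$ by $\II_C=\ker\phi$. There is an exact sequence $0\ra\mc{M}\ra\OO_C\ra\OO_{C_0}\ra0$. So $C$ is locally Cohen-Macaulay with cycle $\sum A_i+2\sum B_j$.

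At a node of $C_0$ we have $\II_{C_0}=(z,xy)$ in local coordinates. By generality $\phi(xy)$ generates $\mc{M}$ there. Hence $\II_C$ contains an element $z-uxy$, and \emph{near each node $C$ lies on a smooth surface}.

Let $T$ classify deformations of the configuration together with liftings of the components of $\phi$, each taken up to a unit of $R$. It is the completion of an open subset of a product of projective bundles over the scheme of configurations. In particular $T\ra\Conf$ is smooth. Taking the kernel of the lifted $\phi$ defines $T\ra\Hilb_C$, that is, a map $\psi\colon R^C\ra R^T$.

\emph{The map $\psi$ is surjective.} It suffices to show that $T\ra\Hilb_C$ is injective on $k[\varepsilon]$-points. Suppose a first order deformation in $T$ induces the trivial deformation of $C$. Then each deformed line lies in $C\times\Spec k[\varepsilon]$, so its normal vector field $\theta$ annihilates $\II_C$. For $A_i$ this gives $\theta=0$, since $\II_C=\II_{A_i}$ generically on $A_i$. For $B_j$ the restriction of $\theta$ to $\II_{C_0}$ factors through a map $\mc{M}\ra\OO_{B_j}$, which is zero since $q>0$. As $\II_{C_0}=\II_{B_j}$ generically on $B_j$, again $\theta=0$. So the configuration is constant. The components of the lifted $\phi$ are determined up to units by its kernel, so they are constant too.

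\emph{The kernel of $\psi$ is nilpotent.} This is clear if $\dim R^C=0$. Otherwise the nilradical of $R^C$ is the intersection of the primes of dimension one. It therefore suffices to show the following: every local map from $R^C$ to a complete discrete valuation ring $V$ with residue field $k$ factors through $R^T$ after a finite extension of $V$.

Let $\mc{C}\subset\PP^3_V$ be the corresponding flat family. It is Cohen-Macaulay, and so is its generic fibre $C_\eta$. After extending $V$ we may assume that the reduced irreducible components $\Gamma_l$ of $C_\eta$ are geometrically integral. Let $m_l$ be their multiplicities. Each $\Gamma_l$ specialises to a non-zero effective cycle $\Gamma_l^0$ with connected support, and
\begin{equation}\label{eq.cycle}
\sum_l m_l\Gamma_l^0=\sum_iA_i+2\sum_jB_j.
\end{equation}
Thus $m_l\leq2$. If $m_l=2$ then $\Gamma_l^0$ is a sum of distinct lines $B_j$. Being connected it is a single $B_j$, so $\Gamma_l$ is a line. Let $b'\leq b$ be the number of components with $m_l=2$. They are pairwise disjoint.

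The nilradical $\mc{M}_\eta$ of $\OO_{C_\eta}$ has no sections with finite support. It is supported on these $b'$ lines and has generic length one on each. Hence it is a direct sum of line bundles $\OO_{\Gamma_l}(q_l)$. Since $\cH^0(\OO_C(-q-1))=0$, semicontinuity gives $\cH^0(\OO_{C_\eta}(-q-1))=0$, so $q_l\leq q$. The Euler characteristic of the reduced curve $(C_\eta)_{\mathrm{red}}$ is at most its number of components, which is at most $a+2b$. Therefore
\[
\chi(\OO_{C_0})+b(q+1)=\chi(\OO_C)=\chi(\OO_{C_\eta})\leq a+2b+b'(q+1).
\]
By \eqref{eq.q}, $b'=b$. By \eqref{eq.cycle} the remaining components specialise to sums of distinct lines $A_i$, hence to single lines by connectedness. So the components of $\mc{C}$ are families of lines $\mc{A}_i$ and $\mc{B}_j$ lifting $A_i$ and $B_j$.

Suppose $A_i$ and $B_j$ meet in a point $w$. By flatness the element $z-uxy$ lifts to the ideal of $\mc{C}$. So near $w$ the family lies in a regular scheme of dimension $3$, in which $\mc{A}_i$ and $\mc{B}_j$ are divisors through $w$. Their intersection has positive dimension at $w$ and meets the closed fibre only in $w$. Hence it meets the generic fibre, and the determinant for $\mc{A}_i$ and $\mc{B}_j$ vanishes in $V$. The lines thus form a $V$-point of $\Conf$.

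Their union $\mc{C}_0=\mc{C}_{\mathrm{red}}$ is therefore flat with closed fibre $C_0$. The kernel of $\OO_{\mc{C}}\ra\OO_{\mc{C}_0}$ is then flat, with closed fibre $\mc{M}$ and generic fibre $\mc{M}_\eta$. It is annihilated by the ideal of $\bigcup\mc{B}_j$, because this holds on the generic fibre. So it is isomorphic to $\bigoplus_j\OO_{\mc{B}_j}(q)$. The surjection from $\II_{\mc{C}_0}$ onto it is a $V$-point of $T$ which induces $\mc{C}$.
\end{proof}

\begin{thm}\label{thm.space}
Murphy's law holds up to nilpotents for smooth connected curves in $\PP^3$.
\end{thm}
\begin{proof}
Given a singularity $\Sigma$, Lemma \ref{lem.conf} and Proposition \ref{prop.double} give a curve $C$ such that $R^C_{\mathrm{red}}\cong R^T_{\mathrm{red}}$, where $R^T$ is smoothly equivalent to $\Sigma$. By Proposition \ref{prop.two} there is a smooth connected curve $Y\subset\PP^3_k$ with $R^Y$ smoothly equivalent to $R^C$. Passing to the reduced ring commutes with adjoining power series variables. Hence $R^Y_{\mathrm{red}}$ is smoothly equivalent to $\Sigma_{\mathrm{red}}$.
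\end{proof}

\begin{cor}\label{cor.space}
If $k$ has characteristic $p>0$, there is a smooth connected curve in $\PP^3_k$ with no embedded lifting to characteristic zero.
\end{cor}
\begin{proof}
Take $\Sigma=k$, which comes from $\Spec\mathbb{F}_p$. For the curve $Y$ of Theorem \ref{thm.space}, $p$ is nilpotent in $R^Y$. So no point of characteristic zero in the Hilbert scheme of $\PP^3_\ZZ$ specialises to $Y$.
\end{proof}

\end{document}
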